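\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\step}[1]{\par\smallskip\noindent\textit{#1}}
\newcommand{\ind}{\mathbf 1}
\newcommand{\cI}{\mathcal I}
\newcommand{\bx}{\mathbf x}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\sums}{\sideset{}{^*}\sum}

\title[Clique-free graphs: the dependence on $r$]{Independent sets and fractional
colorings of $K_r$-free graphs: the optimal dependence on $r$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
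Davies, Dhawan, Methuku, Nguyen, and Seo proved that every $K_r$-free graph has a random
independent set containing each vertex of degree $d$ with probability
$\Omega(\frac1r\frac{\log d}{d})$, and they asked for the correct dependence on $r$.
We show that a $K_r$-free graph meets any sufficiently small demands $\phi$ satisfying
\[
 \sum_{y\in N(v)}\phi(y)\le\frac{c}{\log r}\log\frac1{\phi(v)}\qquad\text{for all }v,
\]
where $c>0$ is absolute. In particular, $\chi_f(G)=O(\Delta\log r/\log\Delta)$.
We also replace $1/r$ by $1/\log r$ in their degree-sequence bound on the independence
number. Thus $\alpha(G)=\Omega(\frac{n\log d}{d\log r})$ at average degree $d$, as suggested
by Bansal, Gupta, and Guruganesh. A random construction shows that these bounds are tight
up to absolute constants for all $3\le r\le d$, and that Shearer's leading constant $1$
fails for $K_r$-free graphs when $r\ge52$. For demands that depend only on the degree of
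the vertex itself, we reach the optimal bound up to a factor of $\log\log d$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and main results}

Let $G$ be a graph with $n$ vertices, and let $\cI(G)$ be its family of independent sets.
Shearer~\cite{She83} proved that if $G$ is triangle-free with average degree $d$, then its
independence number satisfies $\alpha(G)\ge(1-o(1))n\log d/d$. Ajtai, Erd\H{o}s, Koml\'os,
and Szemer\'edi~\cite{AEKS} conjectured that excluding any fixed clique $K_r$ gives
\begin{equation}\label{eq:aeks}
 \alpha(G)\ge c_r\frac{n\log d}{d}\qquad(d\ge2)
\end{equation}
for some $c_r>0$. Shearer~\cite{She95} came within a factor of $\log\log d$. The conjecture
was recently proved by OpenAI~\cite{OAI}, and Kang~\cite{Kang} showed that one can take
$c_r=\Omega(1/r)$.

The factor $1/r$ cancels the whole gain over the greedy bound once $r\ge\log d$. For large
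$r$, the best previous estimate is $\alpha(G)=\Omega(\frac nd\sqrt{\log d/\log r})$, due to
Bansal, Gupta, and Guruganesh~\cite{BGG}; see~\cite{DKPS} for its coloring versions.
Bansal, Gupta, and Guruganesh raised the possibility that \eqref{eq:aeks} holds with
$c_r=\Omega(1/\log r)$, and they observed that this would be optimal for $r\ge\log d$.
Alon~\cite{Alon} had proved a bound of this order when every neighborhood is $r$-colorable.

Kelly and Postle~\cite{KP} introduced a local form of such questions. For
$\phi\colon V(G)\to[0,1]$, a \emph{$\phi$-coloring} of $G$ is the law of a random
independent set that contains each vertex $v$ with probability at least $\phi(v)$. The
fractional chromatic number $\chi_f(G)$ is the least $q$ for which the constant demand
$1/q$ can be met. Put
\[
 g(d):=\frac{\log(d+2)}{d+1}.
\]
The closest earlier result is the following theorem, which settled a conjecture
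from~\cite{KP}.

\begin{theorem}[{Davies--Dhawan--Methuku--Nguyen--Seo~\cite[Theorem 1.5]{DDMNS}}]
\label{thm:source}
There is an absolute constant $c>0$ such that, for $r\ge4$, every $K_r$-free graph $G$ has
a $\phi$-coloring with $\phi(v)=\frac cr\,g(d_G(v))$.
\end{theorem}

The authors of~\cite{DDMNS} ask for the optimal dependence on $r$. Our main theorem is a
local-demand bound with $\log r$ in place of $r$. In the next three statements, $\kappa>0$
is a sufficiently small absolute constant, $r\ge3$ is an integer, and $G$ is any $K_r$-free
graph. We write $\Delta_G(v)$ for the largest degree of a vertex in $N_G(v)\cup\{v\}$.

\begin{theorem}\label{thm:main}
The graph $G$ has a $\phi$-coloring for every $\phi\colon V(G)\to(0,\kappa]$ such that
\begin{equation}\label{eq:demand}
 \sum_{y\in N_G(v)}\phi(y)\le\frac{\kappa}{\log r}\log\frac1{\phi(v)}\qquad(v\in V(G)).
\end{equation}
In particular, this holds for $\phi(v)=\frac{\kappa}{2\log r}\,g(\Delta_G(v))$. Hence
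$\chi_f(G)=O(\Delta\log r/\log\Delta)$ if $G$ has maximum degree $\Delta\ge2$.
\end{theorem}

The degree-sequence bound~\cite[Corollary 1.6]{DDMNS} improves in the same way.

\begin{theorem}\label{thm:sequence}
If $G$ has $n$ vertices and average degree $d$, then
\[
 \alpha(G)\ge\frac{\kappa}{\log r}\sum_{v\in V(G)}g(d_G(v))
 \ge\frac{\kappa}{\log r}\cdot\frac{n\log(d+2)}{d+1}.
\]
\end{theorem}

This proves the bound proposed in~\cite{BGG}. For demands of exactly the shape in
Theorem~\ref{thm:source}, we fall short of $1/\log r$ by a doubly logarithmic factor.

\begin{theorem}\label{thm:own}
The graph $G$ has a $\phi$-coloring with
\[
 \phi(v)=\frac{\kappa\,g(d_G(v))}{\min\{r,\ \log r\cdot\log\log(d_G(v)+16)\}}.
\]
\end{theorem}

The first term in the minimum is taken from Theorem~\ref{thm:source}, and the second is new.
Finally, the factor $\log r$ is necessary throughout the range $3\le r\le d$, including when
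$r$ is fixed and $d\to\infty$.

\begin{theorem}\label{thm:upper}
For all integers $d\ge r\ge3$, there is a $K_r$-free graph $G$ of maximum degree at most $d$
with $\alpha(G)/|V(G)|=O(\frac{\log d}{d\log r})$, where the implied constant is absolute.
For fixed $r$ and $d\to\infty$, these graphs satisfy
\[
 \frac{\alpha(G)}{|V(G)|}\le(\gamma_r+o(1))\frac{\log d}{d},\qquad
 \gamma_r:=\frac{4(r-2)}{(r-1)\log(r-1)}.
\]
\end{theorem}

So the best constant in \eqref{eq:aeks} is $\Theta(1/\log r)$. Dhawan, Janzer, and
Methuku~\cite{DJM} showed that Shearer's constant $1-o(1)$ persists when any fixed
$3$-colorable graph is excluded, and \cite[Question 11.1]{DDMNS} asks whether it persists
for every fixed clique. Since $\gamma_r<1$ for $r\ge52$, both parts of that question have a
negative answer for these $r$. (The average degree of our graphs is at most $d$, and it
tends to infinity by Tur\'an's theorem.)

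\subsection{Weighted independent sets}

Our lower bounds come from one inequality for a partition function. For a nonnegative
vertex weight $\lambda$, let
\[
 Z_G(\lambda):=\sum_{I\in\cI(G)}\prod_{v\in I}(e^{\lambda(v)}-1).
\]

\begin{theorem}\label{thm:Z}
Let $C_0:=2200$. If $r\ge3$, $G$ is $K_r$-free, and $\lambda,w$ are positive vertex weights,
then
\[
 \log Z_G(\lambda)\ge\sum_vw(v)\log\frac{e\lambda(v)}{w(v)}
 -C_0\log r\sum_{xy\in E(G)}w(x)w(y).
\]
\end{theorem}

Write $\alpha_u(G)$ for the largest $u$-weight of an independent set. A lifting argument
converts Theorem~\ref{thm:Z} into a bound for an arbitrary objective weight $u$.

\begin{corollary}\label{cor:weighted}
Let $r\ge3$, let $G$ be $K_r$-free, and let $u,w$ be positive vertex weights with $w\le1/e$.
Put $\ell:=\log(1/w)$. Then
\[
 \alpha_u(G)\ge\frac14\sum_vu(v)w(v)-C_0\log r\sum_{xy\in E(G)}
 \max\Bigl\{\frac{u(x)}{\ell(x)},\frac{u(y)}{\ell(y)}\Bigr\}w(x)w(y).
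\]
\end{corollary}

\subsection{Comparison with the recent proofs}

The descriptions of~\cite{OAI,Kang} given here follow the account in~\cite{DDMNS}. We use
the strategy of OpenAI~\cite{OAI}: maximize an entropy potential, which originates in work
of Davies~\cite{Davies}, and bound the weighted triangles at the maximizer by repeatedly
splitting vertices. Lemma~\ref{lem:spread} is a version of the weight-change argument
in~\cite{OAI,Kang,DDMNS}, and it uses Kang's neighborhood restriction. Those arguments make
up to $r-2$ successive restrictions, which is the source of their factor $r$.

The main new ingredient is Lemma~\ref{lem:soften}. It allows the constraints in a dense part
of the graph to be relaxed without increasing the partition function. Its proof is an
interpolation, in the general spirit of Guerra and Toninelli~\cite{GT}, in which the
Motzkin--Straus inequality~\cite{MS} determines the sign of the derivative. To apply it, we
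need a splitting lemma whose final degree bound is polynomial in the inverse of the loss.
We keep the enlarging sets and the iteration from~\cite{OAI,Kang,DDMNS}, but we replace
their random walks and couplings by ball growing, as used for example by Leighton and
Rao~\cite{LR}.

\subsection{Notation}

Graphs are finite and simple, logarithms are natural unless a base is shown, and
$0\log0=0$. For a vector $p$ on a finite set $V$, we write $p(A):=\sum_{x\in A}p(x)$.
Products and inequalities of vectors are coordinatewise. For a symmetric matrix $K$, we
write $\ip{p}{Kq}:=\sum_{x,y}K(x,y)p(x)q(y)$. We put $z_+:=\max\{z,0\}$. The formula
$g(d)=\int_0^1(1+z(d+1))^{-1}\,dz$ shows that $g$ is decreasing and convex. Since
$\log z\le(z-1)/\sqrt z$ for $z\ge1$, we also have
\begin{equation}\label{eq:g}
 g(d)\le(d+2)^{-1/2}.
\end{equation}

\section{Proof overview}

\subsection{The cost of triangles}
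The right side of Theorem~\ref{thm:Z} is an entropy minus a price for each edge. Suppose
that $w$ maximizes such a potential. When we select a vertex and delete its neighbors, the
potential drops by a linear term and by the price of the edges inside the deleted
neighborhood. An induction therefore works if the triangle weight is small compared with the
edge weight. Maximality alone gives this only when the price of an edge is polynomial in $r$.

\subsection{Classes and soft pairs}
We partition the vertices at random into $m=r^{O(1)}$ classes. Only a $1/m$ fraction of the
edge weight lies inside the classes, so those edges can be given price $m$. Edges between
classes receive a price $b=O(\log r)$.

We then allow a pair of vertices in different classes to be \emph{soft}. Both vertices of a
soft pair may be selected, at a multiplicative penalty. Selecting one does not delete the
other, so soft pairs do not enlarge the deleted neighborhoods. The softening lemma applies
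to two sets $A,B$ in different classes. It replaces every prohibition between them by a
penalty $r^{-O(1)}$, and it compensates by putting a tiny charge on all vertices of $A\cup B$
and all pairs in $A\times B$. The partition function does not increase, while the price of
each relaxed edge drops from $b$ to $b/2$. The factor $\log r$ in our theorems is the
logarithm of this penalty.

\subsection{An extremal counterexample}
Choose a system in which the potential exceeds the logarithm of the partition function by as
much as possible. No softening can raise its potential, so the prohibited pairs between
classes are very sparse on every set of moderate weight. Vertex splitting shows that almost
all triangles lie within neighborhoods of moderate weight. Hence few triangles use such a
pair. The deletion calculation then gives a contradiction.

\subsubsection*{Organization}
Section~\ref{sec:deduce} deduces the lower bounds from Theorem~\ref{thm:Z}.
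Section~\ref{sec:potential} introduces the potential, and Section~\ref{sec:soften} proves
the softening lemma. Sections~\ref{sec:triangles} and~\ref{sec:existence} prove
Theorem~\ref{thm:Z} using a splitting lemma, which is proved in Section~\ref{sec:split}.
Section~\ref{sec:upper} gives the construction, and Section~\ref{sec:end} discusses what
remains open.

\section{Weighted independent sets and local demands}\label{sec:deduce}

Throughout this section we assume Theorem~\ref{thm:Z} and write $V=V(G)$.

\begin{proof}[Proof of Corollary~\ref{cor:weighted}]
Take $\lambda\equiv\log2$, so that $Z_G(\lambda)=|\cI(G)|$. Each $I\in\cI(G)$ satisfies
$1\le e^{\alpha_\ell(G)}\prod_{v\in I}w(v)$. Summing over $I$ gives
$\log|\cI(G)|\le\alpha_\ell(G)+w(V)$. Since $\log\log2>-1/2$ and $\ell\ge1$,
Theorem~\ref{thm:Z} implies
\begin{equation}\label{eq:ell}
 \alpha_\ell(G)\ge\frac12\sum_v\ell(v)w(v)-C_0\log r\sum_{xy\in E(G)}w(x)w(y).
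\end{equation}

Rescale $u$ so that $u\ge\ell$, and let $n_v$ be the power of two with
$n_v\le u(v)/\ell(v)<2n_v$. Define a graph $G^*$ on the pairs $(v,i)$ with
$i\in\mathbb Z/n_v\mathbb Z$. Join $(x,i)$ to $(y,j)$ when $xy\in E(G)$ and
$i\equiv j\pmod{\min\{n_x,n_y\}}$. Projection to $G$ is a homomorphism, so $G^*$ is
$K_r$-free. Each edge $xy$ has $\max\{n_x,n_y\}$ preimages. Give $(v,i)$ the weights $w(v)$
and $\ell(v)$.

Let $I^*$ be independent in $G^*$, and let $j$ be a uniform residue modulo $\max_vn_v$. The
set $\{v:(v,j\bmod n_v)\in I^*\}$ is independent in $G$. Its expected $u$-weight is
$\sum_{(v,i)\in I^*}u(v)/n_v\ge\ell(I^*)$. Thus $\alpha_u(G)\ge\alpha_\ell(G^*)$, and
applying \eqref{eq:ell} to $G^*$ finishes the proof.
\end{proof}

We use the standard duality criterion~\cite[Lemma 3.1]{DDMNS}: a $\phi$-coloring exists if
and only if $\alpha_u(G)\ge\sum_vu(v)\phi(v)$ for all positive $u$.

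\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume $\kappa\le1/(128C_0)$ and put $w:=8\phi$. Then $w\le1/e$ and
$\ell\ge\frac12\log(1/\phi)$, so \eqref{eq:demand} gives
$w(N_G(v))\le16\kappa\ell(v)/\log r$. Bound the maximum in Corollary~\ref{cor:weighted} by
the sum of its two terms. For every positive $u$, this yields
\[
 \alpha_u(G)\ge\Bigl(\frac14-16C_0\kappa\Bigr)\sum_vu(v)w(v)\ge\sum_vu(v)\phi(v).
\]
Now let $\phi(v)=\frac{\kappa}{2\log r}g(\Delta_G(v))$. Every neighbor $y$ of $v$ has
$\Delta_G(y)\ge d_G(v)$, so $\phi(N_G(v))\le\frac{\kappa}{2\log r}\log(d_G(v)+2)$. By
\eqref{eq:g}, $\log(1/\phi(v))\ge\frac12\log(d_G(v)+2)$. Hence \eqref{eq:demand} holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sequence}]
Apply Corollary~\ref{cor:weighted} with $u\equiv1$ and $w(v):=\varepsilon g(d_G(v))$, where
$\varepsilon:=1/(16C_0\log r)$. By \eqref{eq:g}, $\ell(v)\ge\frac12\log(d_G(v)+2)$. An edge
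$xy$ with $d_G(x)\le d_G(y)$ therefore contributes at most
\[
 \frac{2\varepsilon^2g(d_G(x))^2}{\log(d_G(x)+2)}=\frac{2\varepsilon^2g(d_G(x))}{d_G(x)+1}
\]
to the edge sum. Charging it to $x$ bounds that sum by $2\varepsilon^2\sum_vg(d_G(v))$. Thus
$\alpha(G)\ge\frac{\varepsilon}{8}\sum_vg(d_G(v))$. The second inequality follows from the
convexity of $g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:own}]
For $j\ge0$, let $U_j:=\{v:2^j\le d_G(v)+1<2^{j+1}\}$. By Theorem~\ref{thm:main} and random
thinning, there is a random independent set $I_j\subseteq U_j$ containing each vertex of
$U_j$ with probability exactly $p_j:=c(j+1)2^{-j}/\log r$, where $c\in(0,1/6]$ is absolute.
Put $h_j:=\lceil\log_2(j+2)\rceil$, and declare $j$ \emph{active} with probability
$1/(4h_j)$. Make all these choices independently. Place a vertex $v\in U_j$ in $I$ if
\begin{enumerate}
\item $j$ is active and $v\in I_j$;
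\item no index in $(j,j+h_j]$ is active; and
\item $v$ has no neighbor in any $I_k$ with $k>j+h_j$.
\end{enumerate}
Then $I$ is independent. Condition (2) fails with probability at most $1/4$, because $h_j$
is nondecreasing. As $p_k$ is nonincreasing, condition (3) fails with probability at most
$2^{j+1}p_{j+h_j+1}\le c(j+2+h_j)2^{-h_j}\le1/4$. Condition (1) is independent of these two
conditions, so
\[
 \mathbb P(v\in I)\ge\frac{p_j}{8h_j}
 =\Omega\Bigl(\frac{g(d_G(v))}{\log r\cdot\log\log(d_G(v)+16)}\Bigr).
\]
Average this distribution with the one from Theorem~\ref{thm:source}, applied with
$\max\{r,4\}$.
\end{proof}

\section{The potential and the deletion inequality}\label{sec:potential}

\subsection{Systems}
Fix $r\ge3$ and set
\[
 \theta:=30r,\quad m:=6(9\theta)^5,\quad t_*:=480m^2,\quad
 \delta:=\frac1{30t_*^5},\quad \beta:=\lceil33\log m\rceil,\quad b:=2\beta.
\]
We have $\log_2m\le43+5r$, $\log m\le33\log r$, and $2r/\delta\le m^{16}$. Consequently
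\begin{equation}\label{eq:parameters}
 \theta\ge2r+2+\log_2m,\qquad \beta\ge\delta+2\log\frac{2r}{\delta},\qquad
 2\le b\le m,\qquad b+1\le C_0\log r.
\end{equation}
Note that $\beta$ and $b$ are integer multiples of $\delta$.

Fix a $K_r$-free graph $G$ on $V$ and a partition $V=V_1\cup\dots\cup V_m$ into
\emph{classes}, which may be empty.

\begin{definition}
A \emph{system} $(K,\lambda)$ consists of a vector $\lambda\ge0$ and a symmetric matrix $K$
on $V$ such that
\begin{itemize}
\item $K(x,y)=m\,\ind_{xy\in E(G)}$ if $x,y$ lie in the same class, and
\item $K(x,y)\in\{0,\delta,2\delta,\dots,b\}$ if they lie in different classes.
\end{itemize}
A pair is \emph{hard} if it is an edge of $G$ inside a class, or if it joins two classes and
has $K(x,y)=b$. Put $J(x,y):=0$ for hard pairs and $J(x,y):=e^{-K(x,y)/2}$ otherwise.
\end{definition}

In particular, $J(x,x)=1$. For a function $f$ of finite sequences $\bx=(x_1,\dots,x_n)$ of
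vertices, write $\sums_{\bx}f(\bx):=\sum_{n\ge0}\frac1{n!}\sum_{\bx\in V^n}f(\bx)$. The
\emph{partition function} of a system is
\[
 Z(K,\lambda):=\sums_{\bx}\prod_i\lambda(x_i)\prod_{i<j}J(x_i,x_j).
\]
It is continuous in $\lambda$ and lies between $1$ and $e^{\lambda(V)}$. Put
$\lambda^x(y):=\lambda(y)J(x,y)$. Separating the first entry of a sequence gives
\begin{equation}\label{eq:derivative}
 \frac{d}{ds}Z(K,s\lambda)\Big|_{s=1}=\sum_x\lambda(x)Z(K,\lambda^x).
\end{equation}

\subsection{The potential}
Call $w\ge0$ \emph{admissible} if it vanishes wherever $\lambda$ does. Define
\[
 \Phi_{K,\lambda}(w):=\sum_xw(x)\log\frac{e\lambda(x)}{w(x)}-\frac12\ip{w}{Kw},\qquad
 F(K,\lambda):=\sup_{w\text{ admissible}}\Phi_{K,\lambda}(w),
\]
and let $\psi(z):=z\log z-z+1$.

\begin{lemma}\label{lem:max}
The supremum is attained, and $F$ is continuous in $\lambda$. Every maximizer $w$ satisfies
$\lambda(x)=w(x)e^{(Kw)(x)}$ for all $x$. If $w+\xi$ is admissible, then
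\begin{equation}\label{eq:expand}
 \Phi_{K,\lambda}(w+\xi)=F(K,\lambda)
 -\sum_{x:\,w(x)>0}w(x)\psi\Bigl(1+\frac{\xi(x)}{w(x)}\Bigr)-\frac12\ip{\xi}{K\xi}.
\end{equation}
\end{lemma}

\begin{proof}
The potential is continuous and tends to $-\infty$ as $w(V)\to\infty$, so a maximizer
exists. If $\lambda(x)>0$, the partial derivative in $w(x)$ tends to $+\infty$ as
$w(x)\downarrow0$. Hence $w(x)>0$ and this derivative vanishes, which is the stated
equation. Substituting the equation into $\Phi_{K,\lambda}$ gives \eqref{eq:expand}. It also
gives $w\le\lambda$. Thus $F$ is the maximum over $p\in[0,1]^V$ of the jointly continuous
function $\sum_x\lambda(x)p(x)\log(e/p(x))-\frac12\ip{\lambda p}{K\lambda p}$, so $F$ is
continuous.
\end{proof}

\subsection{The deletion inequality}
Let $N_K(x)$ be the set of vertices forming a hard pair with $x$. For a maximizer $w$, put
\[
 \tau(x):=\sum_{y,z\in N_K(x)}K(y,z)w(y)w(z).
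\]

\begin{lemma}\label{lem:deletion}
For every vertex $x$,
$F(K,\lambda^x)\ge F(K,\lambda)-\frac12(Kw)(x)-\frac12\tau(x)$.
\end{lemma}

\begin{proof}
Obtain $w'$ from $w$ by setting the weights on $N_K(x)$ to zero. This vector is admissible
for $\lambda^x$. By \eqref{eq:expand} and the definition of $\lambda^x$,
\[
 \Phi_{K,\lambda^x}(w')=F(K,\lambda)-w(N_K(x))-\frac12\tau(x)
 -\frac12\sum_{y\notin N_K(x)}K(x,y)w(y).
\]
Now use $K(x,y)\ge2$ for $y\in N_K(x)$.
\end{proof}

\section{Softening hard pairs}\label{sec:soften}

Let $A,B$ be subsets of two different classes. The \emph{softening} of $(K,\lambda)$ at
$(A,B)$ is the system $(K',\lambda')$ defined as follows. For $x\in A$ and $y\in B$, set
\[
 K'(x,y)=K'(y,x):=\begin{cases}\beta&\text{if $xy$ is hard},\\
 K(x,y)+\delta&\text{otherwise}.\end{cases}
\]
Set $\lambda':=e^{-\delta/2}\lambda$ on $A\cup B$, and leave all other values unchanged.

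\begin{lemma}\label{lem:soften}
Every softening satisfies $Z(K',\lambda')\le Z(K,\lambda)$.
\end{lemma}

\begin{proof}
We interpolate between the two systems and show that the partition function does not
increase along the way.

\step{1. The interpolation.}
For $s\in[0,1]$, let $\lambda_s:=e^{-rs}\lambda$ on $A\cup B$, and let
\[
 J_s(x,y)=J_s(y,x):=e^{-rs}\bigl(J(x,y)+s\,\ind_{xy\text{ hard}}\bigr)\qquad(x\in A,\ y\in B).
\]
Elsewhere, $\lambda_s=\lambda$ and $J_s=J$. Put
\[
 W_s(\bx):=\prod_i\lambda_s(x_i)\prod_{i<j}J_s(x_i,x_j),\qquad Z_s:=\sums_{\bx}W_s(\bx).
\]
Then $Z_0=Z(K,\lambda)$. Let $\varepsilon:=\delta/(2r)$. We have
$\lambda_\varepsilon=\lambda'$, and $\varepsilon e^{-\delta/2}\ge e^{-\beta/2}$ by
\eqref{eq:parameters}. So $J_\varepsilon$ is entrywise at least the matrix $J$ of the
softened system, and $Z_\varepsilon\ge Z(K',\lambda')$. It suffices to prove $dZ_s/ds\le0$.

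\step{2. The derivative.}
Let $n_A,n_B$ count the entries of $\bx$ in $A,B$, with multiplicity. Put
$p_{\bx}(y):=\lambda_s(y)\prod_iJ_s(y,x_i)$, so that
\[
 W_s(\bx,y,z)=W_s(\bx)p_{\bx}(y)p_{\bx}(z)J_s(y,z).
\]
The exponential factors in $W_s(\bx)$ have product $e^{-rs(n_An_B+n_A+n_B)}$. The only other
dependence on $s$ is one factor $s$ for each pair of positions occupied by a hard pair
between $A$ and $B$. Since $J_s\le1$, the terms of length $n$ contribute
$O(rn^2\lambda(V)^n/n!)$ to the derivative, so we may differentiate term by term. Removing
the two positions whose factor $s$ is differentiated gives
\begin{align}
 \frac{dZ_s}{ds}
 &=\sums_{\bx}W_s(\bx)\Bigl(e^{-rs}\sum_{\substack{y\in A,\ z\in B\\ yz\text{ hard}}}
   p_{\bx}(y)p_{\bx}(z)-r(n_An_B+n_A+n_B)\Bigr)\notag\\
 &\le\sums_{\bx}W_s(\bx)\bigl(p_{\bx}(A)p_{\bx}(B)-r(n_An_B+n_A+n_B)\bigr).\label{eq:slope}
\end{align}

\step{3. Using the excluded clique.}
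By the inequality of arithmetic and geometric means,
\begin{equation}\label{eq:amgm}
 2p_{\bx}(A)p_{\bx}(B)\le\frac{n_B+1}{n_A+1}\,p_{\bx}(A)^2+\frac{n_A+1}{n_B+1}\,p_{\bx}(B)^2.
\end{equation}
The Motzkin--Straus theorem~\cite{MS} states that a nonnegative vector $p$ on a $K_r$-free
graph with vertex set $A$ satisfies $2\sum_{yz\in E}p(y)p(z)\le(1-\frac1{r-1})p(A)^2$. On
$A\times A$, the matrix $J_s$ is the indicator of nonadjacency in $G$, diagonal included.
Hence
\[
 W_s(\bx)p_{\bx}(A)^2\le r\sum_{y,z\in A}W_s(\bx,y,z).
\]
Appending $y,z$ raises $n_A$ by two and does not change $n_B$. A sequence has $n_A(n_A-1)$
ordered pairs of distinct positions in $A$. Therefore
\begin{align*}
 \sums_{\bx}W_s(\bx)\frac{n_B+1}{n_A+1}\,p_{\bx}(A)^2
 &\le r\sums_{\bx:\,n_A\ge2}W_s(\bx)\,n_A(n_A-1)\frac{n_B+1}{n_A-1}\\
 &\le r\sums_{\bx}W_s(\bx)\,n_A(n_B+1).
\end{align*}
The same holds with $A$ and $B$ exchanged. Together with \eqref{eq:amgm}, these two bounds
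show that \eqref{eq:slope} is nonpositive.
\end{proof}

Call a system \emph{saturated} if no softening increases $F$. Let $H$ be the symmetric
$0/1$ matrix of the hard pairs that join different classes.

\begin{corollary}\label{cor:sparse}
Let $w$ be a maximizer for a saturated system, and let $0\le p\le mw$. Then
\[
 \ip{p}{Hp}\le\delta\bigl(p(V)^2+2m^2p(V)\bigr).
\]
\end{corollary}

\begin{proof}
Softening at $(A,B)$ changes the value of the potential at $w$ by at least
\[
 \beta\ip{w\ind_A}{Hw\ind_B}-\delta w(A)w(B)-\frac\delta2\bigl(w(A)+w(B)\bigr).
\]
Saturation thus gives $\ip{w\ind_A}{Hw\ind_B}\le\delta(w(A)w(B)+w(A)+w(B))$. Let $S$ contain
each $x$ in the support of $w$ independently with probability $p(x)/(mw(x))$. Apply the last
inequality to $A=S\cap V_i$ and $B=S\cap V_j$. Take expectations, sum over ordered pairs
$i\ne j$, and multiply by $m^2$.
\end{proof}

\section{Bounding triangles at a maximizer}\label{sec:triangles}

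\subsection{A splitting lemma}
A \emph{weighted graph} $(a,\mu)$ on a finite set $U$ consists of a positive vector $\mu$
and a symmetric matrix $a$ with entries in $[0,1]$ and zero diagonal. Put
\begin{gather*}
 \deg(x,S):=\sum_{y\in S}a(x,y)\mu(y),\qquad\deg(x):=\deg(x,U),\qquad
 D:=\sum_x\mu(x)\deg(x),\\
 T:=\sum_{x,y,z}\mu(x)\mu(y)\mu(z)\,a(x,y)a(x,z)a(y,z).
\end{gather*}
A \emph{triangle} is an ordered triple that contributes a positive term to $T$. We call
$(a,\mu)$ \emph{spread} if
\begin{equation}\label{eq:spread}
 \sum_x\mu(x)\bigl(\deg(x,S)-\theta t\bigr)_+\le e^{-t}
 \qquad\text{for all }S\subseteq U\text{ and }t\ge\log(2+\mu(S)).
\end{equation}

A \emph{splitting} of $(a,\mu)$ is a weighted graph $(a',\mu')$ on a set $U'$, with a map
$\pi\colon U'\to U$, such that $\mu'=\mu\circ\pi$, each $a'(x',y')$ is $0$ or
$a(\pi x',\pi y')$, and each ordered pair $(x,y)$ has at most one preimage $(x',y')$ with
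$a'(x',y')>0$. We mark the quantities of a splitting by primes. A splitting of a splitting
is again a splitting. We have $D'\le D$. Each triangle lifts to at most one triangle, and
$T-T'$ is the total weight of the triangles that do not lift.

\begin{lemma}\label{lem:split}
Let $(a,\mu)$ be spread and let $t\ge9\theta$. There is a splitting with all degrees at most
$t^5$ and with $T-T'\le48(T+D)/t$.
\end{lemma}

We prove this in Section~\ref{sec:split}. For the rest of the present section, let $w$ be a
maximizer for a system $(K,\lambda)$. On the support $U$ of $w$, consider the weighted graph
\[
 a:=K/m,\qquad\mu:=mw.
\]
Inside a class, $a$ is the adjacency matrix of $G$. Also $D=m\ip{w}{Kw}$.

\subsection{Maximizers are spread}

\begin{lemma}\label{lem:spread}
The weighted graph $(a,\mu)$ is spread.
\end{lemma}

\begin{proof}
By \eqref{eq:expand} and maximality, every vector $\xi\ge-\mu$ on $U$ satisfies
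\begin{equation}\label{eq:stable}
 \sum_x\mu(x)\psi\Bigl(1+\frac{\xi(x)}{\mu(x)}\Bigr)+\frac12\ip{\xi}{a\xi}\ge0.
\end{equation}
Fix $S\subseteq U$, $\sigma\ge2$, and a class $V_i$. Put $R:=2+\mu(S)$ and
$A:=\{x\in U\cap V_i:\deg(x,S)\ge\sigma\}$. We claim that
\begin{equation}\label{eq:tail}
 \mu(A)\le R^{2r+1}e^{-\sigma}.
\end{equation}
Assume $A\ne\emptyset$. Start with $C:=A$. While some $v\in C$ has
$\mu(N_G(v)\cap C)>\mu(C)/R^2$, replace $C$ by $N_G(v)\cap C$. The vertices used, together
with any vertex of the current set, form a clique. So there are at most $r-2$ replacements,
and the final set satisfies
\[
 \mu(C)\ge R^{-2(r-2)}\mu(A),\qquad\ip{\mu\ind_C}{a\mu\ind_C}\le\mu(C)^2/R^2.
\]
Put $s:=R^2/\mu(C)$ and $\xi:=s\mu\ind_C-\mu\ind_S$. We have $\psi(0)=1$,
$\psi(1+s)\le s\log(1+s)$, and $\psi(s)\le1+s\log(1+s)$. The sum in \eqref{eq:stable} is
therefore at most $\mu(S)+R^2\log(1+s)$, even if $C$ meets $S$. Moreover,
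\[
 \tfrac12\ip{\xi}{a\xi}\le\tfrac12R^2-\sigma R^2+\tfrac12\mu(S)^2.
\]
Since $\mu(S)+\mu(S)^2/2\le R^2/2$, inequality \eqref{eq:stable} gives
$\sigma\le1+\log(1+s)$. Thus
\[
 e^{\sigma-2}\le e^{\sigma-1}-1\le s\le R^{2r-2}/\mu(A),
\]
and \eqref{eq:tail} follows from $e^2\le R^3$.

Let $t\ge\log R\ge\log2$. Sum \eqref{eq:tail} over the classes and integrate over
$\sigma\ge\theta t$. The left side of \eqref{eq:spread} is then at most
$me^{(2r+1-\theta)t}$, which is at most $e^{-t}$ by \eqref{eq:parameters}.
\end{proof}

\subsection{The triangle bound for a saturated system}

\begin{corollary}\label{cor:triangles}
If the system is saturated, then $\sum_xw(x)\tau(x)\le\frac56\ip{w}{Kw}$.
\end{corollary}

\begin{proof}
First apply Lemma~\ref{lem:split} with $t=9\theta$. The splitting has
$T'\le\sum_{x'}\mu'(x')\deg'(x')^2\le t^5D$, so $T\le t^5D+(T+D)/2$. Hence
\begin{equation}\label{eq:T}
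 T\le3(9\theta)^5D=mD/2.
\end{equation}

Next we bound
\[
 T_H:=\sum_{x,y,z}\mu(x)\mu(y)\mu(z)\,H(x,y)a(x,z)a(y,z).
\]
Apply Lemma~\ref{lem:split} with $t=t_*$. As $H\le ma$, the triangles that do not lift
contribute at most $48m(T+D)/t_*\le D/10$ to $T_H$. For $z'\in U'$, put
\[
 p_{z'}(x):=\mu(x)\sum_{x'\in\pi^{-1}(x)}a'(z',x').
\]
At most one summand is nonzero, so $0\le p_{z'}\le\mu$. Also
$p_{z'}(U)=\deg'(z')\le t_*^5$. By Corollary~\ref{cor:sparse}, the triangles that lift
contribute at most
\[
 \sum_{z'}\mu'(z')\ip{p_{z'}}{Hp_{z'}}\le\delta(t_*^5+2m^2)D'\le D/15.
\]
Thus $T_H\le D/6$.

Finally,
\[
 m^2\sum_xw(x)\tau(x)=\sum_{x\in U}\ \sum_{y,z\in N_K(x)\cap U}\mu(x)\mu(y)\mu(z)a(y,z).
\]
If $y$ and $z$ both lie in the class of $x$, then $a(x,y)=a(x,z)=1$. These terms total at
most $T$. In every other term, $H(x,y)=1$ or $H(x,z)=1$. Since $ma\ge1$ on all hard pairs,
those terms total at most $2mT_H$. By \eqref{eq:T}, the whole sum is at most
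$\frac56mD=\frac56m^2\ip{w}{Kw}$.
\end{proof}

\section{The existence proof}\label{sec:existence}

\begin{proposition}\label{prop:main}
Every system satisfies $\log Z(K,\lambda)\ge F(K,\lambda)$.
\end{proposition}

\begin{proof}
Put $\Gamma:=F-\log Z$, and suppose that $\Gamma(K_0,\lambda_0)>0$. There are finitely many
possible matrices $K$, and $\Gamma$ is continuous in $\lambda$. We may therefore choose a
system $(K,\lambda)$ that maximizes $\Gamma$ subject to $0\le\lambda\le\lambda_0$. Let $w$
maximize its potential. A softening increases neither $\lambda$ nor, by
Lemma~\ref{lem:soften}, the partition function. Hence $(K,\lambda)$ is saturated.

For $0<s<1$, the choice of $(K,\lambda)$ gives
\[
 \log Z(K,\lambda)-\log Z(K,s\lambda)\le F(K,\lambda)-F(K,s\lambda)\le w(V)\log(1/s),
\]
where the second inequality evaluates $\Phi_{K,s\lambda}$ at $w$. Divide by $1-s$, let
$s\uparrow1$, and use \eqref{eq:derivative}. We obtain
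\begin{equation}\label{eq:size}
 \sum_x\lambda(x)\frac{Z(K,\lambda^x)}{Z(K,\lambda)}\le w(V).
\end{equation}

On the other hand, $\Gamma(K,\lambda^x)\le\Gamma(K,\lambda)$ for every $x$. By
Lemmas~\ref{lem:max} and~\ref{lem:deletion},
\begin{align*}
 \lambda(x)\frac{Z(K,\lambda^x)}{Z(K,\lambda)}
 &\ge w(x)\exp\bigl((Kw)(x)+F(K,\lambda^x)-F(K,\lambda)\bigr)\\
 &\ge w(x)\Bigl(1+\frac{(Kw)(x)-\tau(x)}2\Bigr).
\end{align*}
Sum over $x$ and apply Corollary~\ref{cor:triangles}. The left side of \eqref{eq:size} is at
least $w(V)+\frac1{12}\ip{w}{Kw}$, so $\ip{w}{Kw}=0$. Since $w$ and $\lambda$ have the same
support, $K$ vanishes on that support. But then $\log Z(K,\lambda)=\lambda(V)=F(K,\lambda)$,
contradicting $\Gamma(K,\lambda)>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Z}]
Assign the vertices to the $m$ classes independently and uniformly. Let $K$ equal $m$ on
edges inside classes, $b$ on the other edges, and $0$ on nonedges. Then $J$ is the indicator
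of nonadjacency in $G$. Grouping sequences by their sets of entries shows that
$Z(K,\lambda)=Z_G(\lambda)$. The expected value of $K$ on an edge is at most $b+1$. So some
partition has
\[
 \tfrac12\ip{w}{Kw}\le(b+1)\sum_{xy\in E(G)}w(x)w(y).
\]
The theorem follows from Proposition~\ref{prop:main} and \eqref{eq:parameters}.
\end{proof}

\section{Vertex splitting by ball growing}\label{sec:split}

We now prove Lemma~\ref{lem:split}. First, every splitting of a spread weighted graph is
spread. Indeed, if $S'\subseteq U'$ and $S:=\pi(S')$, then $\mu(S)\le\mu'(S')$ and
$\sum_{x'\in\pi^{-1}(x)}\deg'(x',S')\le\deg(x,S)$. The function $z\mapsto(z-\theta t)_+$ is
nondecreasing and superadditive on $[0,\infty)$, so \eqref{eq:spread} for $S$ implies
\eqref{eq:spread} for $S'$.

\begin{lemma}[Reduction step]\label{lem:reduce}
Let $t\ge9\theta$, and let $(a,\mu)$ be spread with all degrees at most $e^t$. There is a
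splitting with all degrees at most $t^5$ and with $T-T'\le24(T+D)/t$.
\end{lemma}

\begin{proof}
We divide each neighborhood into groups of small weight with few edges between them, and
then make one copy of the vertex for each group.

\step{1. Remove light edges.}
Set all entries of $a$ below $e^{-2t}$ to zero. This is a splitting, and it lowers $T$ by at
most $3e^{-2t}\sum_x\mu(x)\deg(x)^2\le3D/t$. Steps 2--4 take place in the resulting weighted
graph.

\step{2. Grow a set from each vertex.}
For $v\in U$, define
\[
 S_1(v):=\{y:a(v,y)>0\},\qquad S_{i+1}(v):=S_i(v)\cup\{y:\deg(y,S_i(v))\ge e^{-2t}\}.
\]
By Step 1, $\mu(S_1(v))\le e^{3t}$. Double counting gives
$\sum_y\mu(y)\deg(y,S)\le e^t\mu(S)$ for every $S$, so
$\mu(S_{i+1}(v))\le(1+e^{3t})\mu(S_i(v))$. For $k:=\lceil t^2\rceil+1$, it follows that
$\log(2+\mu(S_k(v)))\le4tk\le8t^3$.

Say that $x$ is \emph{bad for $v$} if $\deg(x,S_k(v))>t^5$. Since $t^5\ge8\theta t^3+1$,
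inequality \eqref{eq:spread} with parameter $8t^3$ gives
\begin{equation}\label{eq:bad}
 \mu(\{x:x\text{ is bad for }v\})\le e^{-8t^3}\le1/t.
\end{equation}

\step{3. Divide a neighborhood into groups.}
Fix $x$, and put
\[
 \nu(y):=a(x,y)\mu(y),\qquad L_x(A,B):=\sum_{y\in A,\ z\in B}\nu(y)\nu(z)a(y,z).
\]
Let $Y_x$ be the set of $v$ such that $a(x,v)>0$ and $x$ is not bad for $v$. Start with
$Y:=Y_x$. Until $Y$ is empty, we remove from it a nonempty set $B$ satisfying
\begin{equation}\label{eq:cut}
 L_x(B,Y\setminus B)\le\frac4tL_x(B,U)+\frac{\nu(B)}t.
\end{equation}
If some $v\in Y$ has $\sum_{z\in Y}a(v,z)\nu(z)<1/t$, take $B:=\{v\}$ and discard it. Then
\eqref{eq:cut} holds.

Otherwise choose any $v\in Y$ and put $B_i:=S_i(v)\cap Y$. Now $\nu(B_1)\ge1/t$, and hence
$L_x(B_1,Y)\ge t^{-2}$. Also $L_x(B_k,Y)\le\deg(x)^2\le e^{2t}$. Since
$(1+4/t)^{k-1}\ge e^{3t}>t^2e^{2t}$, some $i<k$ satisfies
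\[
 L_x(B_{i+1},Y)\le(1+4/t)L_x(B_i,Y).
\]
Take $B:=B_i$ and call it a \emph{group at $x$}. The last inequality gives
$L_x(B,B_{i+1}\setminus B)\le\frac4tL_x(B,U)$. Every $y\in Y\setminus B_{i+1}$ has
$\deg(y,S_i(v))<e^{-2t}$, so
\[
 L_x(B,Y\setminus B_{i+1})\le e^{-2t}\deg(x)\le t^{-2}\le\nu(B)/t.
\]
This proves \eqref{eq:cut}. Since $x$ is not bad for $v$, the group also satisfies
$\nu(B)\le\deg(x,S_k(v))\le t^5$.

The removed sets partition $Y_x$. Summing \eqref{eq:cut} over them, we see that the ordered
pairs $(y,z)$ that do not lie in a common group at $x$ contribute at most
\begin{equation}\label{eq:corner}
 2L_x(U\setminus Y_x,U)+\frac8tL_x(U,U)+\frac2t\deg(x)
\end{equation}
to $L_x(U,U)$.

\step{4. Split.}
Let $U'$ consist of the pairs $(x,B)$ with $B$ a group at $x$, and let $\pi(x,B):=x$. Put
$a'((x,B),(y,B')):=a(x,y)$ if $y\in B$ and $x\in B'$, and put $a':=0$ on all other pairs.
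This is a splitting with all degrees at most $t^5$. A triangle lifts if, at each of its
three vertices, the other two lie in a common group.

We have $\sum_x\mu(x)L_x(U,U)\le T$. Since $L_x(\{v\},U)\le\mu(v)\deg(v)$, inequality
\eqref{eq:bad} gives $\sum_x\mu(x)L_x(U\setminus Y_x,U)\le D/t$. Multiply \eqref{eq:corner}
by $\mu(x)$, sum over $x$, and multiply by three to account for the three vertices of a
triangle. The weight lost in this step is at most $(24T+12D)/t$. Adding the loss from Step 1
proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:split}]
Put $t_j:=2^jt$, and choose $N$ so that all degrees are at most $e^{t_N}$. Apply
Lemma~\ref{lem:reduce} with the parameters $t_N,t_{N-1},\dots,t_0$ in turn. This is possible
because splittings remain spread and $t_j^5\le e^{t_{j-1}}$. Neither $T$ nor $D$ ever
increases, so the total loss is at most $\sum_{j\ge0}24(T+D)/t_j=48(T+D)/t$.
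\end{proof}

\section{A matching construction}\label{sec:upper}

We superimpose randomly placed complete multipartite graphs. Random multipartite blocks are
familiar from work of Dudek and R\"odl~\cite{DR} on the Erd\H{o}s--Rogers problem and of
Mattheus and Verstraete~\cite{MV} on Ramsey numbers.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Put
\[
 q:=r-1,\qquad k:=\Bigl\lceil\frac{2\log(4d)}{\log q}\Bigr\rceil,\qquad
 s:=\Bigl\lfloor\frac{d}{k(q-1)}\Bigr\rfloor.
\]
Since $d\ge r$, we have $k=O(\log d/\log r)$. If $s=0$, take $G=K_q$, whose independence
ratio is $1/q<k/d$. So assume $s\ge1$, and put $h:=qs$. Then $d/(2k)\le h\le2d$.

Let $n$ be a large multiple of $h$. Let $Q$ be the disjoint union of $n/h$ complete
$q$-partite graphs with parts of size $s$. Let $G_0$ be the union of $k$ copies of $Q$,
placed on the same $n$ vertices by independent uniform bijections. Its maximum degree is at
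most $k(q-1)s\le d$.

An independent set of $Q$ lies in one of $q^{n/h}$ sets of size $n/q$, obtained by choosing
a part in each component. A fixed set of size $2n/h$ is therefore independent in a random
copy of $Q$ with probability at most $q^{n/h}q^{-2n/h}$. The expected number of independent
sets of this size in $G_0$ is at most
\[
 \binom{n}{2n/h}q^{-kn/h}\le\Bigl(\frac{(eh/2)^2}{q^k}\Bigr)^{n/h}
 \le\Bigl(\frac e4\Bigr)^{2n/h},
\]
which tends to zero as $n\to\infty$.

Color each edge of $G_0$ by the first copy that contains it. With $d$ and $r$ fixed, a given
pair is an edge of a given copy with probability $O(1/n)$, and a given triple lies in one
component of that copy with probability $O(1/n^2)$. Hence the expected number of triangles
that are not monochromatic is $O(1)$. Delete a vertex from each of them to obtain $G$. Every
clique of $G$ is monochromatic, so $G$ is $K_r$-free. With probability tending to one, at
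most $\sqrt n$ vertices are deleted. For large $n$, some outcome therefore has
\[
 \frac{\alpha(G)}{|V(G)|}\le\frac{2+1/d}{h}\le\frac{6k}{d}.
\]
For fixed $r$ and $d\to\infty$, we have $h=(1+o(1))\frac{qd\log q}{2(q-1)\log d}$, which
gives the constant $\gamma_r$.
\end{proof}

\section{Concluding remarks}\label{sec:end}

For $3\le r\le d$, our results determine up to absolute constants both the least
independence ratio and the greatest fractional chromatic number of a $K_r$-free graph of
maximum degree at most $d$. As noted in~\cite[Section 1.1]{BGG}, a bound of the strength of
Theorem~\ref{thm:sequence} implies that the Lov\'asz theta function has integrality gap at
most $d(\log\log d)^{O(1)}/\log^2d$ on graphs of maximum degree $d$.

We have not proved that the demands $\frac{c}{\log r}g(d_G(v))$ can be met in every
$K_r$-free graph. Theorem~\ref{thm:main} meets them, up to a constant, at each vertex $v$
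with $\Delta_G(v)=O(d_G(v))$. Theorem~\ref{thm:sequence} meets them in total, and
Theorem~\ref{thm:own} meets them everywhere up to a factor of $\log\log d_G(v)$. The
obstruction is the maximum in Corollary~\ref{cor:weighted}. Replacing it by the geometric
mean of its two terms would suffice, but the lift in Section~\ref{sec:deduce} does not give
this.

Unlike the proof in~\cite{DDMNS}, ours provides no efficient algorithm, because
Lemma~\ref{lem:soften} only compares partition functions. It also leaves open whether
$\chi(G)=O(\Delta\log r/\log\Delta)$ for the ordinary chromatic number, and whether Shearer's
constant $1$ is valid for $K_r$-free graphs with $4\le r\le51$.

\end{document}
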